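\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathcal E}
\newcommand{\VV}{\mathcal V}
\newcommand{\MM}{\mathcal M}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
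\newcommand{\dd}{\,\mathrm d}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\title{Non-uniqueness of invariant measures for the white-forced Navier--Stokes equation in an infinite pipe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Navier--Stokes equation in the pipe $\R\times(-1,1)$ with no-slip walls and zero flux. It is driven by a bounded deterministic force and by a white-in-time noise whose law is invariant under translations along the pipe. We show that the problem is globally well-posed. We then prove that, for every viscosity and every such noise of small intensity, non-degenerate noises included, there is a smooth force, periodic in space and time, for which the equation has any prescribed number of linearly independent invariant measures. This persists under small perturbations of the force. Hence the uniqueness problem of Kuksin and Shirikyan \cite{KS17}, recently answered positively for forces that decay at infinity \cite{Zha26}, has a negative answer in general.
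\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the invariant measures of the stochastic Navier--Stokes (NS) equation
\begin{equation}\label{NS}
\begin{cases}
\partial_tu+(u\cdot\nabla)u+\nabla p-\nu\Delta u=h+\sigma\partial_tW,\qquad (x,y)\in D:=\R\times(-1,1),\\
\dive u=0,\qquad u|_{\partial D}=0,\qquad \int_{-1}^1u_1\dd y=0,\qquad u|_{t=0}=u_0,
\end{cases}
\end{equation}
when the forcing does not decay as $|x|\to\infty$. Here $\nu,\sigma>0$, and $h\in L^\infty(\R_+\times D)$ is deterministic.

Let $H_\loc$ be the space of fields $u=\nabla^\perp\psi=(\partial_y\psi,-\partial_x\psi)$ with $\psi\in H^1_\loc(\overline D)$ and $\psi|_{\partial D}=0$. It carries the topology of $L^2_\loc(\overline D)$. Put $H:=H_\loc\cap L^2$ and $V:=H\cap H^1_0$. The noise is
\begin{equation}\label{noise}
W(t,x,y):=\sum_{k\ge1}\int_\R g_k(x-x',y)\,\beta_k(t,\mathrm dx'),\qquad 0<\sum_{k\ge1}\|g_k\|_{H^2}^2<\infty,
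\end{equation}
where the $\beta_k$ are independent cylindrical Wiener processes on $L^2(\R)$, and the fields $g_k\in V\cap H^2$ vanish for $|x|\ge1$. Thus $W$ is homogeneous in $x$ and has a finite range of dependence. If the span of the $g_k$ is $L^2$-dense among the fields of $V$ supported in $\{|x|\le 1\}$, then the noise is \emph{non-degenerate}: $\langle W(1),e\rangle$ has positive variance for every $e\in H\setminus\{0\}$.

\subsection{The main results}
\subsubsection{Global well-posedness under homogeneous noise}
A homogeneous Gaussian field is unbounded, so the solutions cannot be expected to stay in uniformly local spaces. We require uniformity of the local moments instead. Let $D_j:=(j,j+1)\times(-1,1)$.

\begin{definition}\label{defsol}
The law of an $H_\loc$-valued random field $u_0$ is \emph{admissible} if $\sup_j\E\|u_0\|_{L^2(D_j)}^r<\infty$ for all $r\ge1$, and the translates $u_0(\cdot+j,\cdot)$, $j\in\Z$, are tight in $H_\loc$.

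A \emph{solution} of \eqref{NS} is an adapted process with paths in $C(\R_+;H_\loc)\cap L^2_\loc(\R_+;H^1_\loc(\overline D))$, vanishing on $\partial D$, which satisfies the equation against divergence-free test fields in $C_c^\infty(D)$, and for which
\begin{equation}\label{mom}
\sup_{j\in\Z}\E\,\NN_j(u)^r<\infty,\qquad \NN_j(u):=\sup_{t\le T}\|u\|^2_{L^2(D_j)}+\int_0^T\|\nabla u\|^2_{L^2(D_j)}\dd t,
\end{equation}
for all $T>0$ and $r\ge1$.
\end{definition}

\begin{theorem}\label{MT1}
Let $u_0$ be independent of the noise and have an admissible law $\lambda$. Then \eqref{NS} has a unique solution, and it is adapted to the filtration generated by $u_0$ and the $\beta_k$. The law $\mathfrak P_t^*\lambda$ of $u(t)$ is admissible and depends on $u_0$ only through $\lambda$.
\end{theorem}

If $h$ is $T$-periodic in time, an \emph{invariant measure} is an admissible law $\mu$ with $\mathfrak P_T^*\mu=\mu$.

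\subsubsection{Non-uniqueness of the invariant measure}
\begin{theorem}\label{MT2}
Let $\nu>0$, let $W$ be any noise of the form \eqref{noise}, and let $m\ge2$. There is $C_*>0$ such that, for every sufficiently large integer $\ell$, one can find $\sigma_0,\delta_0>0$ with the following property. For each $\sigma\in(0,\sigma_0]$ there are $T>0$ and a smooth force $h_*$, which is $T$-periodic in $t$, is $2\ell$-periodic in $x$, and satisfies
\begin{equation}\label{hbound}
\|h_*\|_\infty+\sup_t\|h_*(t)\|_{L^2((0,2\ell)\times(-1,1))}\le C_*,
\end{equation}
such that the following statements hold for every force $h$ with the same periods and $\|h-h_*\|_\infty\le\delta_0$.
\begin{enumerate}
\item Equation \eqref{NS} has $m$ linearly independent invariant measures, each of which is invariant under the translation $x\mapsto x+2\ell$.
\item There are two disjoint closed sets $\mathcal A_0,\mathcal A_1\subset H_\loc$ and two smooth bounded deterministic initial data whose solutions $u^0,u^1$ satisfy
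\[\PP\{u^i(kT)\in\mathcal A_i\}\ge\tfrac35\qquad\text{for all }k\ge0,\ i=0,1.\]
\end{enumerate}
\end{theorem}

Kuksin and Shirikyan \cite[Open Problem 1]{KS17} asked for a proof of uniqueness and mixing of the invariant measure for the randomly forced pipe flow with no decay condition at infinity. Zhao \cite{Zha26} proved both at zero flux, for a steady force $h\in H$ and a sufficiently non-degenerate noise of finite energy. In that setting the infinite-energy part of a solution dies out, and the invariant measure lives on $H$.

Theorem \ref{MT2} concerns the opposite regime, in which energy is injected along the whole pipe. It shows that the answer is then negative. Non-degeneracy of the noise does not restore uniqueness, and neither does a small generic perturbation of the force. Since $C_*$ does not depend on $\ell$, the mean square of $h_*$ per unit length can be made arbitrarily small.

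\subsection{Literature review and the strategy of the proof}
\subsubsection{Literature review}
On a torus or in a bounded domain, sufficiently non-degenerate noise makes the 2D NS equation uniquely ergodic at every viscosity; see \cite{FM95,HM06} and the book \cite{KS12}. On the torus this is also known in the presence of a time-periodic force \cite{DD08}. In unbounded domains, uniqueness and mixing were obtained in \cite{N22,NZ24,Zha26} for noises of finite energy.

Much less is known for noises that do not decay. Invariant measures for Ginzburg--Landau equations in infinite volume were constructed in \cite{EH01,Rou02}. For the Burgers equation on the line they are classified by the conserved mean velocity \cite{BCK14,DGR21}. In \eqref{NS} the analogous parameter, the flux, is fixed.

Several invariant measures were recently found for the NS equation on the torus \cite{LLS26} and for its Galerkin truncations \cite{HS26}. Those results rely on a degenerate noise that leaves a subspace invariant. To our knowledge, Theorem \ref{MT2} is the first non-uniqueness result for the pipe flow.

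In one space dimension, noise is usually expected to erase all memory. The known exception is the cellular automaton of G\'acs \cite{Gac86,Gac01}, and we use his theorem as a black box (Theorem \ref{Gacs}). Computation has been embedded in fluid flows before, for instance in \cite{CMPP21,OAI26}. Those constructions are three-dimensional and deterministic. Here the velocity field must keep computing while a Gaussian noise repeatedly drives it arbitrarily far from its intended state.

\subsubsection{The strategy of the proof}
We choose $h_*$ so that the flow runs G\'acs's automaton. A symbol is stored in the amplitude of a small vortex, which we call a \emph{packet}. The force moves the packets and makes them collide. There are three difficulties.

\emph{The force cannot observe the flow.} We show that a prescribed force acting for a short time can nevertheless imitate any continuous finite-dimensional feedback. Large and brief forces produce the flows of linearized Euler operators, as in \cite{Cor96,AS06}. Commutators of rapidly oscillating fields then produce stresses that depend linearly on the velocity; this is the anisotropic kinetic alpha effect of \cite{FSS87}. The pressure couples stresses located at different points, and we use this to obtain all finite-rank operators. The convection term supplies squares. The idea of approximating maps, rather than states, by a single control is that of ensemble controllability \cite{AS22}.

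\emph{The noise creates arbitrarily large disturbances.} We must show that they are repaired, and that $k$ given operations all fail with probability at most $\varepsilon^k$. For the first point we build a localized energy out of the Stokes semigroup. It absorbs the pressure flux and, unlike the backward corrector of \cite{Zel07,AZ14}, it is compatible with It\^o's formula. For the second point we condition on the joint failure. Under the conditioned law the noise acquires a drift whose energy is controlled by the entropy \cite{Fol85,BD98}, and each failure needs a fixed amount of this energy nearby.

\emph{A continuous map cannot round every amplitude to a symbol.} After a disturbance, a packet may sit at the threshold between two symbols, and such a state could spread. We let the noise resolve it. We arrange that a push off the threshold is much cheaper than a failure on the large-deviation scale, and then hold each packet for an intermediate, exponentially long time.

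\subsection{Further discussion}
The force $h_*$ is designed for the purpose, and its time period grows like $e^{c/\sigma^2}$. Its dependence on time is used in an essential way, since it supplies the clock of the automaton. We do not know whether uniqueness can fail for a time-independent force, or for a noise of arbitrary prescribed intensity.

\subsection*{Organization of the paper}
Section \ref{secC} contains the control results for finite-energy solutions. Section \ref{secT} transfers them to solutions of \eqref{NS}. In Section \ref{secN} we construct $h_*$ and prove Theorem \ref{MT2}. The localized energy is built in Appendix \ref{appE}, and Theorem \ref{MT1} is proved in Appendix \ref{appW}.

\subsubsection*{Notations}
\begin{itemize}
\item $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(D)$. For open $O\subset D$, we put $\VV(O):=\nabla^\perp C_c^\infty(O)$ and $\VV:=\VV(D)$. The orthogonal projection onto $E\subset H$ is $\mathsf P_E$.
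\item $\Pi$ is the Leray projection, $L:=\Pi\Delta$, $S(t):=e^{\nu tL}$, and $B(u,v):=\Pi(u\cdot\nabla)v$.
\item $\alpha_0:=\pi^2/4$ is the Poincar\'e constant in the variable $y$, and $c_0:=\nu\alpha_0/4$.
\item For a weight $\rho(x)>0$, we write $\|F\|_\rho:=\|\rho F\|$ and $\langle F,F'\rangle_\rho:=\langle\rho F,\rho F'\rangle$. For $\rho_R(x):=(1+x^2/R^2)^{-1/2}$ these become $\|\cdot\|_R$ and $\langle\cdot,\cdot\rangle_R$. The norm with weight $\rho_R(x-x_0)$ is $\|\cdot\|_{R,x_0}$.
\item In Section \ref{secT} and Appendix \ref{appE}, the constants $C,c$ depend only on $\nu$ and $W$ unless stated otherwise.
\end{itemize}

\section{Feedback produced by prescribed forces}\label{secC}
In this section we consider finite-energy solutions of the deterministic equation
\begin{equation}\label{det}
\partial_tu-\nu Lu+B(u,u)=\Pi(h+f).
\end{equation}
A \emph{protocol} is a pair $(T,h)$ with $h\in C_c^\infty((0,T)\times D;\R^2)$. The function $f$ is a \emph{disturbance}, and its \emph{size} is its norm in $L^2((0,T)\times D)$.

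We use the following classical facts \cite{Tem,Ros98}. The Cauchy problem for \eqref{det} is uniquely solvable in $C([0,T];H)\cap L^2(0,T;V)$. For $t>0$, the map $(u(0),f)\mapsto u(t)$ is Lipschitz on bounded sets, is sequentially weakly continuous, and sends bounded sets to bounded subsets of $V$.

The rest of the paper uses only the following result from this section. It is important that $\alpha$ does not depend on $\tau$ or $\Phi$.

\begin{prop}\label{gate}
For any $M\ge1$ and $\kappa\in(0,1)$ there is $\alpha\in(0,1]$ with the following property. Let $\tau\in(0,1]$, let $\phi_1,\dots,\phi_n,p\in H$ with $\|p\|\le2$, and let $\Phi:\R^n\to[0,1]$ be continuous. Then there is a protocol $(T,h)$ with $T>\tau$, $h=0$ on $[0,\tau]$, and $e^{-c_0T}M^2+\alpha^2/c_0\le\kappa$, such that
\[\big\|u(T)-\Phi\big(\langle u(\tau),\phi_1\rangle,\dots,\langle u(\tau),\phi_n\rangle\big)p\big\|\le\kappa\]
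whenever $\|u(0)\|\le M$ and the disturbance has size at most $\alpha$.
\end{prop}

\begin{definition}
A set $K\subset H$ is \emph{tame} if, for each $\delta>0$, it lies in the $\delta$-neighbourhood (in $H$) of a bounded subset of $V$.

A map $\Theta:H\to H$ is \emph{realizable} if it sends tame sets to tame sets and has the following property. For each tame $K$ and $\delta>0$ there is a protocol with $T\le\delta$ such that $\|u(T)-\Theta(u(0))\|\le\delta$ for all $u(0)\in K$ and all disturbances of size at most $1$.
\end{definition}

A limit of realizable maps, uniform on tame sets, is realizable. So is a composition of two realizable maps: choose the second protocol first, and then make the error of the first small compared with the Lipschitz constant of the second.

For a cut-off $\chi\in C_c^\infty(\R)$ put $J_\chi\nabla^\perp\psi:=\nabla^\perp(\chi(x)\psi)$. By the Rellich theorem, $J_\chi K$ is precompact in $H$ for every tame $K$.

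\begin{prop}\label{real}
If $E\subset H$ is finite-dimensional and $G:E\to E$ is continuous, then the map $u\mapsto u+G(\mathsf P_Eu)$ is realizable.
\end{prop}

\subsection{Linearized Euler flows}
For $U\in\VV$ and $v=\nabla^\perp\psi$, put
\[\MM_Uv:=-B(U,v)-B(v,U)=-\nabla^\perp(U\cdot\nabla\psi)-2\Pi(v\cdot\nabla)U.\]
The first term on the right generates the transport of stream functions, and the second is bounded. Hence $\MM_U$ generates a $C_0$-group on $H\cap H^k$ for each $k\ge0$. If $v$ vanishes near $\supp U$, then $\MM_Uv=0$. Therefore $e^{s\MM_U}-I=(e^{s\MM_U}-I)J_\chi$ for a suitable $\chi$, and the group preserves tameness.

Suppose that $v$ solves
\begin{equation}\label{veq}
\partial_tv-\nu Lv+B(v,v)-\gamma(t)\MM_Uv=\Pi f
\end{equation}
on $[0,T]$, and that $\bar v$ solves the same equation with right-hand side $r_1+r_2$. The usual energy estimate for the difference gives
\begin{equation}\label{stab}
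\|v(T)-\bar v(T)\|\le Ce^{\Lambda}\big(\|v(0)-\bar v(0)\|+\|\Pi f-r_1\|_{L^1H}+\|r_2\|_{L^2V^*}\big),
\end{equation}
where $\Lambda:=C\|\nabla U\|_\infty\int_0^T|\gamma|\dd t+C\int_0^T\|\nabla\bar v\|^2\dd t$. A disturbance of size $1$ contributes at most $\sqrt T$ to the bracket.

\begin{lemma}\label{elem}
The translations $u\mapsto u+p$ with $p\in H$, and the maps $e^{s\MM_U}$ with $U\in\VV$ and $s\in\R$, are realizable.
\end{lemma}
\begin{proof}
Let $0\le\gamma\in C_c^\infty(0,T)$ have integral $1$, and let $\theta(t):=\int_0^t\gamma$. For a translation we may assume $p\in\VV$. Take $h=\gamma p$ and apply \eqref{stab} with $U=0$ and $\bar v=v_0+\theta p$, where $v_0$ approximates $u(0)$ and ranges in a bounded subset of $V$. Then let $T\to0$.

For the second statement we may assume $s=1$. Take $h=\gamma'U+\gamma^2(U\cdot\nabla)U-\nu\gamma\Delta U$. Then $v:=u-\gamma U$ solves \eqref{veq} and equals $u$ at $t=0$ and $t=T$.

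Fix a tame $K$ and $\delta>0$. Using $J_\chi$, write each $u(0)\in K$, up to an error $\delta$, as $u^1+u^2$. Here $u^1$ belongs to a finite subset of $\VV$, while $u^2$ belongs to a bounded subset of $V$ and vanishes near $\supp U$. Let $\nabla^\perp\psi(s):=e^{s\MM_U}u^1$, and put
\[\bar v(t):=u^2+\nabla^\perp\big(\zeta(y)\psi(\theta(t))\big).\]
The cut-off $\zeta\in C_c^\infty(-1,1)$ equals $1$ near $\supp U$ and outside thin layers at the walls. Then
\[r_1=\gamma\nabla^\perp((\zeta-1)\partial_s\psi),\qquad r_2=-\nu L\bar v+B(\bar v,\bar v).\]
By Hardy's inequality, we can choose $\zeta$ so that $(\zeta-1)\psi$ and $(\zeta-1)\partial_s\psi$ have $H^1$-norm at most $\delta$ for $s\in[0,1]$. Once $\zeta$ is fixed, $\bar v$ is bounded in $V$ independently of $T$. As $T\to0$, we therefore have $\|r_2\|_{L^2V^*}\to0$ and $\Lambda\to C\|\nabla U\|_\infty$. So \eqref{stab} gives an error $C_U\delta$.
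\end{proof}

\subsection{Finite-rank operators}
\begin{lemma}\label{lin}
For every finite-rank operator $N$ on $H$, the map $e^N$ is realizable.
\end{lemma}
\begin{proof}
Let $\fg$ be the set of bounded operators $X$ on $H$ such that $X=XJ_\chi$ for some $\chi$ and $e^{sX}$ is realizable for all $s\in\R$. By the Lie--Trotter formulas, $\fg$ is a Lie algebra. It is closed under bounded strong limits with a common $\chi$, because $e^{sX}-I=(e^{sX}-I)J_\chi$ and $J_\chi K$ is precompact for tame $K$. Being convex, it is then also closed under bounded weak limits with a common $\chi$.

Points of $D$ are denoted by $z,z'$. Let $\mathbb S$ be the two-dimensional space of traceless symmetric matrices. For a smooth compactly supported field $A(z)$ of linear maps from $\R^2$ to symmetric matrices, put
\[\DD_Av:=\Pi\dive(Av).\]
This operator depends only on the $\mathbb S$-component of $A$. The operator $\MM_U$ is of this form, with $Av=-U\otimes v-v\otimes U$. Let $\KK$ be the class of operators
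\[v\mapsto\Pi\dive\int k(\cdot,z')v(z')\dd z'\]
with kernels $k\in C_c^\infty(D\times D)$ taking values in the same linear maps. This class is stable under left and right multiplication by $\DD_A$. For $z\notin\supp\mathsf m$ we have
\[(\Pi\dive\mathsf m)(z)=\int\Gamma(z,z')\mathsf m(z')\dd z',\]
where $\Gamma(z,z'):\mathbb S\to\R^2$ is made of third derivatives of the Green function of the strip. It is real-analytic off the diagonal, and it is curl-free and divergence-free in $z$. In particular, $\DD_A\DD_{A'}\in\KK$ if $A$ and $A'$ have disjoint supports.

\step{I} We claim that
\begin{enumerate}
\item[(a)] $[\MM_U,\MM_{U'}]\in\fg$ if $U$ and $U'$ have disjoint supports;
\item[(b)] $[\MM_U,X]\in\fg\cap\KK$ if $X\in\fg\cap\KK$.
\end{enumerate}
For (a), write $\MM=\MM_U$ and $\MM'=\MM_{U'}$. The products $\MM\MM'$ and $\MM'\MM$ are bounded, and
\[e^{s\MM}e^{s\MM'}-e^{s\MM'}e^{s\MM}=\int_0^s\!\!\int_0^s\big(e^{r\MM}\MM\MM'e^{r'\MM'}-e^{r'\MM'}\MM'\MM e^{r\MM}\big)\dd r\dd r'.\]
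So the realizable operator $e^{s\MM}e^{s\MM'}e^{-s\MM}e^{-s\MM'}$ equals $I+s^2X_s$, where $X_s=X_sJ_\chi$ is bounded and tends strongly to $[\MM,\MM']$ as $s\to0$. Its $k$-th power, with $s^2=t/k$, tends to $e^{t[\MM,\MM']}$ uniformly on tame sets. Exchanging $U$ and $U'$ covers $t<0$.

For (b), the operators $s^{-1}(e^{s\MM}Xe^{-s\MM}-X)$ belong to $\fg$, are bounded, and tend strongly to $[\MM,X]$.

\step{II} Let $O,O'\Subset D$ be discs with disjoint closures. We claim that
\begin{equation}\label{AA}
[\DD_A,\DD_{A'}]\in\fg\qquad\text{whenever }\supp A\subset O,\ \supp A'\subset O'.
\end{equation}
Fix a unit vector $n$, with $n^\perp:=(n_2,-n_1)$, and a real function $a\in C_c^\infty(O)$. Put
\[Y=U+iU':=\lambda^{-1}\nabla^\perp(ae^{i\lambda n\cdot z})=e^{i\lambda n\cdot z}Y_\lambda,\qquad Y_\lambda:=ian^\perp+\lambda^{-1}\nabla^\perp a,\]
and
\[P_\lambda:=(2\lambda)^{-1}[\MM_U,\MM_{U'}]=(2\lambda)^{-1}\operatorname{Im}(\MM_{\bar Y}\MM_Y).\]
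In the interior of $D$, the operator $\Pi$ differs from the Leray projection of the plane, a Fourier multiplier, by a smooth kernel. Hence, for $g$ supported in $\supp a$, the function $e^{-i\lambda n\cdot z}\Pi(e^{i\lambda n\cdot z}g)$ is bounded in $H^1(O)$ by $C\|g\|_{H^3}$, and it tends to $(g\cdot n^\perp)n^\perp$ in $H^1(O)$ as $\lambda\to\infty$. It follows that, for $v\in H^4(O)$,
\[w_\lambda:=\lambda^{-1}e^{-i\lambda n\cdot z}\MM_Yv\to a(v\cdot n)n^\perp\qquad\text{in }H^1(O).\]
Since $\lambda^{-1}\MM_{\bar Y}\MM_Yv=-\Pi\dive(\bar Y_\lambda\otimes w_\lambda+w_\lambda\otimes\bar Y_\lambda)$, we obtain
\begin{equation}\label{AKA}
P_\lambda v\to\DD_Av\quad\text{in }H,\qquad Av:=a^2(v\cdot n)\,n^\perp\otimes n^\perp,
\end{equation}
together with the bound $\|P_\lambda v\|\le C\|v\|_{H^4(O)}$. The transpose of $\MM_Y$ is $\varphi\mapsto\Pi((\nabla\varphi+\nabla\varphi^{\mathsf T})Y)$, so the same reasoning gives $\|P_\lambda^{\mathsf T}\varphi\|\le C\|\varphi\|_{H^4(O)}$.

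Let $Q=\DD_{A'}$ with $\supp A'\subset O'$, and assume that $[\MM_U,Q]\in\fg$ for all $U\in\VV(O)$. By the Jacobi identity and (b), $[P_\lambda,Q]\in\fg$. Both $Q$ and $Q^{\mathsf T}$ map $H$ boundedly to $H^4(O)$. So the operators $[P_\lambda,Q]$ are uniformly bounded, and by \eqref{AKA} they tend weakly to $[\DD_A,Q]$. Thus $[\DD_A,Q]\in\fg$.

By polarization, the functions $a^2$ span $C_c^\infty(O)$. As functions of the angle of $n$, the four entries of the $\mathbb S$-component of $v\mapsto(v\cdot n)n^\perp\otimes n^\perp$ span the harmonics of orders $1$ and $3$, so they are linearly independent. These maps therefore span all linear maps $\R^2\to\mathbb S$. Consequently $[\DD_A,Q]\in\fg$ for every $A$ supported in $O$.

By (a), this conclusion applies to $Q=\MM_{U''}$ with $U''\in\VV(O')$. Applying it once more, with $O$ and $O'$ exchanged and $Q=\DD_A$, proves \eqref{AA}.

\step{III} Call a pair of distinct points \emph{regular} if $\Gamma:=\Gamma(z,z')$ and $\Gamma':=\Gamma(z',z)$ are both invertible. Let $O,O'$ be small discs around the two points of a regular pair. Write $T_{p,\phi}v:=\langle v,\phi\rangle p$. We claim that
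\begin{equation}\label{rank1}
T_{p,\phi}\in\fg\qquad\text{for }p=\Pi\dive\mathsf m,\quad\mathsf m\in C_c^\infty(O;\mathbb S),\quad\phi\in\VV(O').
\end{equation}
For $z\in O$ and $z'\in O'$, the commutator \eqref{AA} has the forward kernel $A\Gamma A'$ at $(z,z')$ and the backward kernel $-A'\Gamma'A$ at $(z',z)$. Sums of products are dense in $C_c^\infty(O\times O')$. Hence the operator with these two kernels is still in $\fg$ when $A$ and $A'$ both depend on $(z,z')$.

Take $A=\Gamma'^{-1}X_1$ and $A'=\Gamma^{-1}X_2$, where $X_1,X_2$ are $2\times2$ matrices with entries in $C_c^\infty(O\times O')$. The kernels become $\Gamma'^{-1}X_1X_2$ and $-\Gamma^{-1}X_2X_1$. Now subtract the operator obtained from the pair $(X_2X_1,I)$, with $I$ suitably cut off. The backward kernel cancels, and the forward kernel becomes $\Gamma'^{-1}[X_1,X_2]$. Commutators span the traceless matrices. So $\fg$ contains every operator in $\KK$ with an $\mathbb S$-valued kernel $k\in C_c^\infty(O\times O')$ such that $\tr(\Gamma'k)=0$.

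Let $\phi=\nabla^\perp\varphi$ with $\varphi\in C_c^\infty(O')$, and put
\[g:=\Gamma'\mathsf m(z),\qquad \mathsf n:=\varphi(z')\,\Gamma'^{-1}(g_2,-g_1),\qquad kv:=(\phi(z')\cdot v)\,\mathsf m(z)+(v\cdot\nabla_{z'})\mathsf n.\]
The last term integrates to zero against divergence-free fields, so $k$ is a kernel of $T_{p,\phi}$. Since $\Gamma'$ is divergence-free and curl-free in $z'$,
\[\tr(\Gamma'k)=\phi\cdot g+\dive_{z'}(\Gamma'\mathsf n)=\phi\cdot g+\partial_1(\varphi g_2)-\partial_2(\varphi g_1)=0.\]
This proves \eqref{rank1}.

\step{IV} Up to a bounded term near the diagonal, $\Gamma(z,z')\mathsf m=-\frac1{2\pi}\nabla(\mathsf m:\nabla^2)\log|z-z'|$. The determinant of this map on $\mathbb S$ is a nonzero multiple of $|z-z'|^{-6}$. By analyticity, for each $z$ the pair $(z,z'')$ is regular for an open dense set of points $z''$.

Given arbitrary $z,z'\in D$, choose $z''$ such that $(z,z'')$ and $(z'',z')$ are regular, and take small discs $O,O',O''$ around these points. Let $p$ and $\phi$ be as in \eqref{rank1}, and let $w\in\Delta\VV(O'')$ be a unit vector. Since $\Delta w_0=\dive(\nabla w_0+\nabla w_0^{\mathsf T})$ for $w_0\in\VV$, Step III gives
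\[T_{p,\phi}-\langle p,\phi\rangle T_{w,w}=[T_{p,w},T_{w,\phi}]\in\fg.\]
Letting $w$ run through an orthonormal sequence, we get $T_{p,\phi}\in\fg$. By a partition of unity, applied to $\mathsf m$ and to $\varphi$, this holds for all $\mathsf m\in C_c^\infty(D;\mathbb S)$ and $\phi\in\VV$.

A field in $H$ that is orthogonal to every $\Pi\dive\mathsf m$ is a rigid motion, and hence zero. So every finite-rank operator $N$ is a norm limit of elements of $\fg$, and $e^N$ is realizable.
\end{proof}

\subsection{Nonlinear maps}
\begin{proof}[Proof of Proposition \ref{real}]
\step{I} Fix a unit vector $e\in\VV$ with $b:=B(e,e)\ne0$, and note that $b\perp e$. We first show that
\[\Theta(u):=u-\langle u,e\rangle^2b\]
is realizable. The dilation $\Delta_\lambda:=I+(\lambda-1)T_{e,e}$ is realizable for $\lambda>0$ by Lemma \ref{lin}.

Let $K$ be tame and $\delta>0$. For $u(0)\in K$ put $a:=\langle u(0),e\rangle$. Approximate $u(0)-ae$ within $\delta$ by a field $w\perp e$ from a bounded subset of $V$, and approximate $b$ within $\delta$ by $b'\in V$. Realize $\Delta_\lambda$ with error $\delta$, and then set $h=0$ for a time $\lambda^{-2}$. On this interval compare the solution with
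\[\bar v(t):=\lambda ae+w-t\lambda^2a^2b'.\]
We have
\[\partial_t\bar v-\nu L\bar v+B(\bar v,\bar v)=\lambda^2a^2(b-b')+O_H(\lambda)+O_{V^*}(1).\]
For large $\lambda$, the exponent $\Lambda$ in \eqref{stab} is bounded in terms of $e$ and $K$ only. Hence the state reached is within $C_K\delta$ of $\lambda ae+w-a^2b$. These states form a bounded subset of $V$, so we can now realize $\Delta_{1/\lambda}$, an operator of norm $1$. The result is within $C_K\delta$ of $\Theta(u(0))$.

Let $p\perp\phi$ be nonzero. There is a product $X$ of a finite-dimensional rotation and two dilations with $X^*\phi=e$ and $Xb=-p$. By Lemma \ref{lin}, $X$ and $X^{-1}$ are realizable. So is the map
\[X\Theta X^{-1}:u\mapsto u+\langle u,\phi\rangle^2p.\]

\step{II} By the Weierstrass theorem we may assume that $G$ is a polynomial. Let $Z\perp E$ be an auxiliary space with an orthonormal basis $z_1,\dots,z_k$. In orthonormal coordinates on $E\oplus Z$, the following operations are realizable:
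\begin{itemize}
\item setting a coordinate to zero, as a limit of dilations;
\item adding a constant to a coordinate;
\item adding to a coordinate a multiple of another coordinate, or of its square.
\end{itemize}
We use them to erase the coordinates in $Z$, compute there the components of $G(\mathsf P_Eu)$ by means of $4st=(s+t)^2-(s-t)^2$, add the result to the coordinates in $E$, and erase $Z$ again. The number $k$ needed depends only on $G$. Thus $u\mapsto u-\mathsf P_Zu+G(\mathsf P_Eu)$ is realizable.

Finally, take the $z_i$ far along an orthonormal sequence in $E^\perp\cap\VV(O)$, for a fixed disc $O$. Then $\mathsf P_Zu\to0$ uniformly on tame sets.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gate}]
Fix a unit vector $e\in\VV$. Choose $T'$ with $(M+3)^2e^{-c_0T'}\le\kappa/8$, and put $\mu:=\langle S(T')e,e\rangle>0$. The unforced flow at time $T'$ sends $se$ to $sS(T')e+O(s^2)$. So there is $\epsilon\in(0,1)$ such that the unforced solution issued from $\epsilon se$ satisfies
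\[|\langle u(T'),e\rangle-\mu\epsilon s|\le\mu\epsilon\kappa/16\qquad\text{for all }s\in[0,1].\]
By weak continuity and the energy estimate, there are a finite-dimensional $E\subset H$ and $\alpha\in(0,1]$, with $\alpha^2/c_0\le\kappa/2$, such that
\begin{equation}\label{relax}
|\langle u(T'),e\rangle-\mu\epsilon s|\le\mu\epsilon\kappa/8,\qquad\|u(T')\|\le\kappa/4
\end{equation}
whenever $h=0$, the disturbance has size at most $\alpha$, and $u(0)=\epsilon se+w$ with $s\in[0,1]$, $\|w\|\le M+2$ and $\|\mathsf P_Ew\|\le\alpha$. These choices depend only on $\nu$, $M$ and $\kappa$.

The protocol has four stages.
\begin{enumerate}
\item Wait for a time $\tau$. The state then has norm at most $M+1$ and lies in a bounded subset of $V$.
\item Realize $u\mapsto u-\mathsf P_Eu+\epsilon\Phi(\langle u,\phi_1\rangle,\dots,\langle u,\phi_n\rangle)e$ with error $\alpha$.
\item Wait for a time $T'$. Then \eqref{relax} holds with $s$ equal to the value of $\Phi$, and the state again lies in a bounded subset of $V$.
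\item Realize $u\mapsto u+(\mu\epsilon)^{-1}\langle u,e\rangle p$ with error $\kappa/4$.
\end{enumerate}
The final state differs from $sp$ by at most $\kappa/4+2\cdot\kappa/8+\kappa/4$.
\end{proof}

\section{From finite energy to homogeneous noise}\label{secT}
In this section $u$ is a solution of \eqref{NS}. The statements are written for weights centred at $x=0$. They hold for any centre, with the same constants.

\subsection{Conditioning on rare events}
Here $u_0$ is deterministic and the filtration $\mathcal F_t$ is generated by $\beta=(\beta_k)$. A \emph{tilted measure} is a measure $\QQ=\PP(\,\cdot\,|\,E)$, where $E\in\mathcal F_t$ for some $t$ and $\PP(E)>0$.

\begin{lemma}\label{entropy}
For each tilted measure there is a progressively measurable $H$-valued process $f$, called its \emph{drift}, such that $\sigma\,\mathrm dW=f\dd t+\sigma\,\mathrm d\widetilde W$, where $\widetilde W$ is a noise of the form \eqref{noise} under $\QQ$, and
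\begin{equation}\label{follmer}
\E_\QQ\int_0^\infty\|f\|^2\dd t\le C_W\sigma^2\log\frac1{\PP(E)}.
\end{equation}
Moreover, let $E_1,\dots,E_k\in\mathcal F_t$, and let $\omega_i(t,x)\ge0$ be deterministic weights with $\sum_i\omega_i\le C_0$. Suppose that
\begin{equation}\label{local}
\QQ\Big(E_i\cap\Big\{\iint\omega_i|f|^2\le a\Big\}\Big)\le\frac12
\end{equation}
for every $i$ and every tilted measure. Then $\PP(E_1\cap\dots\cap E_k)\le\exp\big(-ak/(2C_0C_W\sigma^2)\big)$.
\end{lemma}
\begin{proof}
The first part is F\"ollmer's observation \cite{Fol85}. The density $Z_s:=\PP(E|\mathcal F_s)/\PP(E)$ is a continuous martingale, bounded by $1/\PP(E)$ and positive $\QQ$-almost surely. Write $\mathrm dZ=Z\langle\vartheta,\mathrm d\beta\rangle$. By the Girsanov theorem, $\beta-\int\vartheta\dd s$ is a cylindrical Wiener process under $\QQ$, and $\log Z-\frac12\int\|\vartheta\|^2\dd s$ is a local martingale. Localization gives $\frac12\E_\QQ\int\|\vartheta\|^2\dd s\le\log(1/\PP(E))$. The operator $\vartheta\mapsto\sum_kg_k*\vartheta_k$ is bounded from $L^2(\R;\ell^2)$ to $H$. So \eqref{follmer} holds for $f:=\sigma\sum_kg_k*\vartheta_k$.

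For the second part take $E=\bigcap_iE_i$. Then $\QQ(E_i)=1$, and \eqref{local} gives $\E_\QQ\iint\omega_i|f|^2\ge a/2$. Sum over $i$ and use \eqref{follmer}.
\end{proof}

In the rest of this section, $\QQ$ is either a tilted measure with drift $f$, or $\QQ=\PP$ and $f=0$. In the latter case $u_0$ may be random.

\subsection{A local energy bound}
The following lemma is proved in Appendix \ref{appE}.

\begin{lemma}\label{energy}
For $R\ge R_0$ there are bilinear forms $\EE_R(u,F)$ such that $\EE_R(u):=\EE_R(u,u)$ is non-decreasing in $R$, lies between $\frac12\|u\|_R^2$ and $2\|u\|_R^2$, and
\begin{align}
|\EE_R(u,F)-\langle u,F\rangle_R|&\le CR^{-1}\|u\|_R\|F\|_R,\label{E1}\\
|\EE_R(u,(u\cdot\nabla)u)|&\le CR^{-1}\|u\|_R\|\nabla u\|_R^2.\label{E2}
\end{align}
Every solution satisfies
\begin{equation}\label{ito}
\mathrm d\EE_R(u)+2\nu\|\nabla u\|_R^2\dd t=2\EE_R\big(u,h+f-(u\cdot\nabla)u\big)\dd t+\sigma^2q_R\dd t+\mathrm d\mathfrak M,
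\end{equation}
where $0\le q_R\le CR$ and $\mathfrak M$ is a $\QQ$-local martingale with $\mathrm d\langle\mathfrak M\rangle\le C\sigma^2\|u\|_R^2\dd t$.
\end{lemma}

The term \eqref{E2} can be absorbed only while $\|u\|_R\ll R$. To allow for large disturbances in the distant past, we let the width of the weight grow backwards in time. For $t>0$ and $R\ge R_0$, put $R(s):=Re^{c_0\lfloor t-s\rfloor/2}$ and
\begin{align}
\BB&:=e^{-c_0t}\|u_0\|_{R(0)}^2+\int_0^te^{-c_0(t-s)}\big(\|h\|^2_{R(s)}+\|f\|^2_{R(s)}+\sigma^2R(s)\big)\dd s,\label{Bdef}\\
\NN&:=\sup_{(t-1)_+\le s\le t}\|u(s)\|_R^2+\int_{(t-1)_+}^t\|\nabla u\|_R^2\dd s.\notag
\end{align}

\begin{prop}\label{apriori}
There is $c_1>0$ such that, for $r\ge2$, $b>0$ and $0<y\le c_1R^2$,
\[\QQ\{\NN>y,\ \BB\le b\}\le C_r(b/y)^r.\]
\end{prop}
\begin{proof}
Let $\BB(s)$ be the expression \eqref{Bdef} with the integral stopped at $s$, and let
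\[Z(s):=e^{c_0(s-t)}\EE_{R(s)}(u(s))+\frac\nu2\int_0^se^{c_0(s'-t)}\|\nabla u\|^2_{R(s')}\dd s'.\]
Since $\EE_R$ is monotone in $R$, all jumps of $Z$ are downward. If $Z(s)\le c_1R^2$, then $\|u(s)\|^2_{R(s)}\le2c_1e^{c_0}R(s)^2$. For small $c_1$, the cubic term in \eqref{ito} is then at most $\frac\nu2\|\nabla u\|_{R(s)}^2$.

Work on the event $\{\BB(0)\le b\}$, and stop at the first time at which $Z\ge c_1R^2$ or $\BB(s)>b$. Up to that time, \eqref{ito} and the Poincar\'e inequality give $Z\le Cb+\mathfrak M'$, where $\mathfrak M'$ is a martingale with
\[\langle\mathfrak M'\rangle\le C\sup Z\int\sigma^2e^{c_0(s-t)}\dd s\le Cb\sup Z.\]
The Burkholder--Davis--Gundy inequality yields $\E_\QQ\sup Z^r\le C_rb^r$.

On the event $\{\NN>y,\ \BB\le b\}$, either $Z$ reaches $c_1R^2\ge y$, or there is no stopping and $\NN\le C\sup Z$. In both cases $\sup Z\ge y/C$, and Chebyshev's inequality completes the proof.
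\end{proof}

\subsection{Comparison with finite-energy solutions}
The next result says that, in a wide weighted norm, a protocol acts on a noisy infinite-energy solution as it does on a finite-energy one. Its proof uses the energy method of \cite{Ros98}, which was also employed in \cite{Zha26}.

\begin{prop}\label{transfer}
Let $(T_0,h_0)$ be a protocol, let $M,\alpha,\kappa>0$, and let $\mathcal T\subset\VV$ be finite. For every sufficiently large $R$ there is $\sigma_*>0$ with the following property. Let $\sigma\le\sigma_*$ and $t_0\ge0$, and let $h$ and $\QQ$ be arbitrary. Then, outside an event of $\QQ$-probability at most $1/4$, the inequalities
\begin{equation}\label{hyp}
\|u(t_0)\|_R\le M,\qquad\int_0^{T_0}\|(h+f)(t_0+t)-h_0(t)\|_R^2\dd t\le\alpha^2
\end{equation}
imply the existence of a finite-energy solution $\bar u$ of \eqref{det}, with protocol $h_0$, disturbance of size at most $\alpha$, and $\|\bar u(0)\|\le M$, such that
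\begin{align}
|\langle u(t_0+t)-\bar u(t),\phi\rangle|&\le\kappa\qquad(t\le T_0,\ \phi\in\mathcal T),\label{T1}\\
\|u(t_0+T_0)\|_R^2&\le\|\bar u(T_0)\|^2+e^{-c_0T_0}M^2+\alpha^2/c_0+\kappa,\label{T2}\\
\|u(t_0+t)\|_R^2&\le C\Big(1+M^2+\alpha^2+\int_0^t\|h_0\|^2\dd s\Big)\qquad(t\le T_0).\label{T3}
\end{align}
\end{prop}
\begin{proof}
Shift time so that $t_0=0$, and put $F:=h+f-h_0$ and $\zeta:=\sigma(\widetilde W-\widetilde W(0))$.

\step{I} For fixed $R$ and small $\sigma$, the following two properties hold with $\QQ$-probability at least $3/4$, by Doob's inequality:
\begin{enumerate}
\item[(i)] $\sup_{t\le T_0}\|\zeta\|_R\le1/R$;
\item[(ii)] the time integral of the last two terms of \eqref{ito} stays within $\pm1/R$ until $T_0$, or until the first time at which $\|u\|_R\ge\sqrt R$.
\end{enumerate}
It remains to prove a deterministic statement: for large $R$, any path satisfying \eqref{hyp}, (i) and (ii) has the required properties.

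While $\|u\|_R\le\sqrt R$, the term \eqref{E2} is at most $CR^{-1/2}\|\nabla u\|_R^2$. So \eqref{ito} gives \eqref{T3}, together with the same bound for $\int_0^t\|\nabla u\|_R^2\dd s$. For large $R$ the level $\sqrt R$ is therefore never reached.

\step{II} Suppose that the statement fails for paths $(u^k,F^k,\zeta^k)$ with $R_k\to\infty$. For $\varphi\in\VV$, the functions $\langle u^k-\zeta^k,\varphi\rangle$ are equicontinuous in time, and $\zeta^k\to0$ locally. Along a subsequence, $u^k(t)\rightharpoonup\bar u(t)$ in $L^2_\loc$, uniformly in $t$. Together with the gradient bound, this gives strong convergence in $L^2(0,T_0;L^2_\loc)$. We may also assume that $\nabla u^k\rightharpoonup\nabla\bar u$ and $F^k\rightharpoonup\bar F$ locally.

Since $\rho_{R_k}\to1$, we have $\bar u\in L^\infty H\cap L^2V$ and $\|\bar u(0)\|\le M$, and $\bar F$ has size at most $\alpha$. So $\bar u$ is the finite-energy solution with force $h_0+\bar F$, and \eqref{T1} holds for large $k$.

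To obtain \eqref{T2}, put
\[\mathfrak q(u,F):=2\nu|\nabla u|^2-2c_0|u|^2+|c_0^{1/2}u-c_0^{-1/2}F|^2.\]
By the Poincar\'e inequality, this quadratic form has a nonnegative integral over each cross-section. From \eqref{E1}--\eqref{ito} and (ii),
\[e^{c_0T_0}\|u^k(T_0)\|_{R_k}^2+\iint e^{c_0t}\rho_{R_k}^2\mathfrak q(u^k,F^k)\le M^2+e^{c_0T_0}\frac{\alpha^2}{c_0}+2\int_0^{T_0}e^{c_0t}\langle h_0,u^k\rangle_{R_k}\dd t+o(1).\]
The energy equality for $\bar u$ gives
\[e^{c_0T_0}\|\bar u(T_0)\|^2+\iint e^{c_0t}\mathfrak q(\bar u,\bar F)\ge2\int_0^{T_0}e^{c_0t}\langle h_0,\bar u\rangle\dd t.\]
The integral of $\mathfrak q$ is weakly lower semicontinuous. The term containing $h_0$ converges, because $h_0$ has compact support. Subtracting the two relations gives \eqref{T2} for large $k$, which is a contradiction.
\end{proof}

\section{Non-uniqueness of the invariant measure}\label{secN}
Let $\Sigma:=\{1/q,2/q,\dots,1\}$ with $q\ge2$, let $\mathsf F:\Sigma^2\to\Sigma$ be any rule, and put $\kappa:=1/(20q)$. A \emph{vertex} is a point $v=(j,n)\in\Z\times\Z_+$ with $j+n$ even. For $n\ge1$, its \emph{parents} are $v^\pm:=(j\pm1,n-1)$.

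Fix a unit vector $e=\nabla^\perp\psi\in\VV$ such that $\psi$ is odd in $x$, is supported in $\{|x|<1/2\}$, and
\[\mathsf v:=\operatorname{Var}\langle W(1),e\rangle>0.\]
Such a vector exists: otherwise $\partial_x\curl g_k=0$ for all $k$, and hence $W=0$. The field $e$ is invariant under the reflection $u\mapsto(-u_1,u_2)(-x,y)$, which is a symmetry of \eqref{det}. Write $e_{x_0}:=e(\cdot-x_0,\cdot)$, and call $\langle u,e_{x_0}\rangle$ the \emph{amplitude at $x_0$}. An amplitude \emph{encodes} $s\in\Sigma$ if it is within $\kappa$ of $s$.

\begin{prop}\label{simul}
There are an integer $d$ and a constant $C_*$ such that, for every $\varepsilon>0$ and every sufficiently large integer $\ell$, one can find $\sigma_0,\delta_0>0$ with the following property. For each $\sigma\le\sigma_0$ there is a smooth force $h_*$, with periods $T$ and $2\ell$ and satisfying \eqref{hbound}, for which the following holds whenever $\|h-h_*\|_\infty\le\delta_0$.

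Let $u$ be the solution issued from
\begin{equation}\label{data}
u_0=\sum_{j\text{ even}}s_{(j,0)}\,(e_{j\ell-d}+e_{j\ell+d}),\qquad s_{(j,0)}\in\Sigma.
\end{equation}
For $v=(j,n)$, let $a_v$ be the amplitude of $u(nT/2)$ at $j\ell-d$, and let $s_v$ be the least symbol nearest to $a_v$. For $n\ge1$, call $v$ \emph{faulty} if $a_v$ does not encode $s_v$, or if $s_v\ne\mathsf F(s_{v^-},s_{v^+})$. Then, for every finite set $\mathcal S$ of vertices,
\[\PP\{\text{all vertices of }\mathcal S\text{ are faulty}\}\le\varepsilon^{|\mathcal S|}.\]
\end{prop}

\subsection{Construction of the force}
The parameters are chosen in the order in which they appear.

\smallskip\noindent\emph{The mover.} Let $\alpha_1$ be given by Proposition \ref{gate} for $M=2$ and accuracy $\kappa/2$, and put
\[a_1:=\alpha_1^2/(54C_W).\]
Let $C_1$ be the constant in the proof of Lemma \ref{steps} below; it depends only on $\nu$, $W$ and $e$. Choose $\tau$ so small that, with $w:=C_1\tau$,
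\begin{equation}\label{tau}
w+\sqrt\tau\le\kappa,\qquad 2C_1^2\tau/\mathsf v<a_1/4.
\end{equation}
The midpoints between consecutive symbols are called \emph{thresholds}. Let $\varphi:\R\to[0,1]$ be continuous and equal to the nearest symbol at all points whose distance to the thresholds is at least $w$.

Let $(T_1,h_1)$ be the protocol of Proposition \ref{gate} that reads $\langle u(\tau),e\rangle$ and has $\Phi=\varphi$ and $p=e_1$. It rounds the amplitude and moves the packet one unit to the right. Its mirror image moves the packet to the left. We call the translates of these two protocols \emph{movers}.

Choose $R_1\ge R_0+4$ as in Proposition \ref{transfer} for this protocol, with $M=2$, $\alpha=\alpha_1$, accuracy $\tau$, and $\mathcal T=\{e,e_1\}$. Then choose an integer $d\ge R_1$ so large that the following holds. If movers are centred at the points of a $2d$-separated set containing $0$, then their supports are disjoint, and the total force $F$ of those not centred at $0$ satisfies
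\begin{equation}\label{others}
\int_0^{T_1}\|F\|_{R_1}^2\dd t\le\alpha_1^2/9.
\end{equation}

\smallskip\noindent\emph{The collision.} Put $b_0:=C_2(1+\sup_t\|h_1(t)\|^2)$, where $C_2$ is the constant in the proof of Lemma \ref{colls} below; it depends only on $\nu$. Choose $M_0\ge1$ so large that the bound of Proposition \ref{apriori}, with $r=2$, $b=b_0$ and $y=M_0^2$, is at most $1/4$.

Choose $\tau'\in(0,1]$ so small that amplitudes change by at most $\kappa/2$ during $[0,\tau']$, for all solutions of \eqref{det} with $h=0$, $\|u(0)\|\le M_0$ and a disturbance of size at most $1$. Let $\Phi:\R^2\to[0,1]$ be continuous, with
\[\Phi(a_-,a_+)=\mathsf F(s_-,s_+)\qquad\text{whenever }s_\pm\in\Sigma\text{ and }|a_\pm-s_\pm|\le2\kappa.\]
Proposition \ref{gate}, with $M=M_0$ and accuracy $\kappa/2$, gives $\alpha_2$ and a protocol $(T_2,h_2)$ that reads $\langle u(\tau'),e_{\pm d}\rangle$ and has $p=e_{-d}+e_d$. We call its translates \emph{collisions}.

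Choose $R_2\ge3d$ with $c_1R_2^2\ge M_0^2$, as in Proposition \ref{transfer} for this protocol, with $M=M_0$, $\alpha=\alpha_2$, accuracy $\kappa/2$, and $\mathcal T=\{e_{-d},e_d\}$.

\smallskip\noindent\emph{The schedule.} Let $\ell\ge R_2$ be large. In particular, we require that the collisions centred at the points of $2\ell\Z$ have disjoint supports, and that those not centred at $0$ satisfy \eqref{others} with $T_2,R_2,\alpha_2$ in place of $T_1,R_1,\alpha_1$. Let $\delta_0\le1$ be so small that $\delta_0^2R_2\le1$, and that any force $F$ bounded by $\delta_0$ satisfies both versions of \eqref{others}. Finally, for small $\sigma$, put
\begin{equation}\label{nstar}
n_0:=\lceil e^{a_1/(2\sigma^2)}\rceil,\qquad n_*:=\ell-2d+2n_0,\qquad T:=2(n_*T_1+T_2).
\end{equation}
At time $nT/2$, each vertex $(j,n)$ emits two packets, located at $j\ell\pm d$. The force $h_*$ then acts as follows, simultaneously on all packets.
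\begin{enumerate}
\item It applies $\ell-2d$ movers that carry each packet away from $j\ell$, to the point $(j\pm1)\ell\mp d$.
\item It moves each packet one unit back and one unit forward, $n_0$ times.
\item It applies a collision centred at $j'\ell$, for each vertex $(j',n+1)$.
\end{enumerate}
The positions of the packets here are prescribed in advance and do not depend on the flow. They are $2d$-separated at all times. The force $h_*$ is smooth, has periods $T$ and $2\ell$, and satisfies \eqref{hbound} with $C_*$ independent of $\ell$ and $\sigma$.

\subsection{The probability of faults}
A \emph{step} is one application of one mover. Consider a step that starts at time $t_0$ and carries a packet from $x_0$ to $x_1=x_0\pm1$. Let $a$ be the amplitude at $x_0$ at its start, let $a'$ be the amplitude at $x_1$ at its end, and let
\[\xi:=\sigma\langle W(t_0+\tau)-W(t_0),e_{x_0}\rangle.\]
Put $\iota:=1$ if $a$ is at least as large as its nearest threshold (with ties broken in a fixed way), and $\iota:=-1$ otherwise. The step has a \emph{push} if $2w<\iota\xi<3w$. It \emph{succeeds} if
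\begin{enumerate}
\item[(S1)] $\|u(t_0+T_1)\|_{R_1,x_1}\le2$;
\item[(S2)] whenever $a$ encodes a symbol, $a'$ encodes the same symbol;
\item[(S3)] whenever there is a push, $a'$ encodes some symbol.
\end{enumerate}
It \emph{fails} if $\|u(t_0)\|_{R_1,x_0}\le2$ and it does not succeed.

\begin{lemma}\label{steps}
For small $\sigma$, any $k$ distinct steps all fail with probability at most $e^{-a_1k/\sigma^2}$.
\end{lemma}
\begin{proof}
Give a step the weight $\omega:=\rho_{R_1}^2(x-x_0)\mathbf 1_{[t_0,t_0+T_1)}(t)$. Simultaneous steps are $2d$-separated and $d\ge R_1$, so these weights sum to at most $3$. By Lemma \ref{entropy}, it suffices to verify \eqref{local} with the constant $\alpha_1^2/9$. By symmetry we may assume that $x_0=0$ and $x_1=1$.

Suppose that $\|u(t_0)\|_{R_1}\le2$ and $\iint\omega|f|^2\le\alpha_1^2/9$. The other movers, the difference $h-h_*$ and the drift each contribute at most $\alpha_1/3$ to the disturbance. So \eqref{hyp} holds, and outside an event of $\QQ$-probability $1/4$ we obtain the solution $\bar u$ of Proposition \ref{transfer}. We show that the step then succeeds.

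Put $\tilde a:=\langle\bar u(\tau),e\rangle$. Proposition \ref{gate}, \eqref{T1} and \eqref{T2} give
\[|a'-\varphi(\tilde a)|\le\kappa,\qquad\|u(t_0+T_1)\|_{R_1}\le3/2.\]
Since $\rho_R(x-x')\le(1+|x'|/R)\rho_R(x)$, property (S1) follows.

On $[t_0,t_0+\tau]$ we have $h_*=0$. By \eqref{T3}, $\|u\|_{R_1}$ is bounded there by a constant that does not depend on the protocol. Test \eqref{NS}, and the equation for $\bar u$, against $e$, and use \eqref{T1}. For a suitable $C_1=C_1(\nu,W,e)$ we get
\[|\tilde a-a-\xi|\le C_1\tau=w,\qquad|\tilde a-a|\le C_1\tau+\sqrt\tau\le\kappa.\]
If $a$ encodes $s$, then $|\tilde a-s|\le2\kappa$. So $\varphi(\tilde a)=s$, which is (S2). If there is a push, then $\tilde a$ is at distance more than $w$ from every threshold. So $\varphi(\tilde a)\in\Sigma$, which is (S3).
\end{proof}

The collision at a vertex $v=(j,n)$, $n\ge1$, starts at time $t_v:=nT/2-T_2$. It \emph{succeeds} if
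\begin{enumerate}
\item[(C1)] $\|u(nT/2)\|_{R_1,j\ell\pm d}\le2$ for both signs;
\item[(C2)] whenever the amplitudes at $j\ell\pm d$ encode $s_\pm$ at time $t_v$, both encode $\mathsf F(s_-,s_+)$ at time $nT/2$.
\end{enumerate}
Otherwise it \emph{fails}. Unlike a step, a collision is required to succeed whatever the state of the flow at its start.

\begin{lemma}\label{colls}
For large $\ell$ there is $a_2>0$ such that, for small $\sigma$, any $k$ distinct collisions all fail with probability at most $e^{-a_2k/\sigma^2}$.
\end{lemma}
\begin{proof}
Let $R(s)$ and $\BB$ be defined as in \eqref{Bdef}, with $t=t_v$, $R=R_2$ and centre $j\ell$. Give the collision the weight
\[\omega_v(s,x):=e^{-c_0(t_v-s)}\rho^2_{R(s)}(x-j\ell)\mathbf 1_{\{s\le t_v\}}+\rho_{R_2}^2(x-j\ell)\mathbf 1_{\{t_v<s\le t_v+T_2\}}.\]
For every $R$ and $x$,
\begin{equation}\label{sum}
\sum_{i\in\Z}\sup_{|x'|\le2\ell}\rho_R^2(x+x'-2i\ell)\le C(1+R/\ell).
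\end{equation}
Since $R(s)\le\ell e^{c_0(t_v-s)/2}$, the sum $\sum_v\omega_v$ is bounded independently of $\sigma$. By Lemma \ref{entropy}, it suffices to verify \eqref{local} with the constant $\alpha_2^2/9$. So suppose that $\iint\omega_v|f|^2\le\alpha_2^2/9$.

We first bound $\BB$, using \eqref{sum}.
\begin{itemize}
\item The movers contribute at most $C\sup_t\|h_1(t)\|^2$.
\item The initial datum, the drift, the difference $h-h_*$ and the term $\sigma^2R(s)$ contribute at most $C$, provided that $\sigma^2R_2\le1$.
\item All earlier collisions ended at least $(\ell-2d)T_1$ time units before $t_v$. They contribute at most $Ce^{-c_0(\ell-2d)T_1/2}\sup_t\|h_2(t)\|^2$, which is less than $1$ for large $\ell$.
\end{itemize}
Hence $\BB\le b_0$, with $C_2$ depending only on $\nu$. By Proposition \ref{apriori}, $\|u(t_v)\|_{R_2,j\ell}\le M_0$ outside an event of $\QQ$-probability $1/4$.

Now \eqref{hyp} holds, and outside another event of $\QQ$-probability $1/4$ we obtain the solution $\bar u$ of Proposition \ref{transfer}. Proposition \ref{gate} and \eqref{T2} give $\|u(nT/2)\|_{R_2,j\ell}\le3/2$. This implies (C1), because $R_2\ge3d$ and $R_2\ge R_1$. If the incoming amplitudes encode $s_\pm$, then the amplitudes of $\bar u(\tau')$ are within $2\kappa$ of $s_\pm$. So (C2) follows from Proposition \ref{gate} and \eqref{T1}.
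\end{proof}

\begin{proof}[Proof of Proposition \ref{simul}]
Call a vertex \emph{good} if its collision succeeds, none of the $2n_*$ steps of its two packets fails, and each of the two packets has at least one push. For $n=0$ the first condition is omitted. In that case \eqref{data} satisfies (C1), and both amplitudes encode $s_{(j,0)}$.

\step{I} We show that faults are caused by nearby vertices that are not good. Let $v$ be good. By (C1), (S1) and induction, all steps of its packets succeed. By (S3) and (S2), each packet encodes some symbol when it reaches the next collision.

Suppose that the parents of $v$ are good as well, or that $v$ lies in row $0$. By (C2) or \eqref{data}, both packets of $v$ encode $s_v$ when they are emitted. By (S2), they still encode $s_v$ on arrival.

Applying this to $v^-$ and $v^+$ and using (C2) at $v$, we see that $v$ is not faulty if $v$, its parents and its grandparents are good. These are at most six vertices, and each vertex plays such a role for at most six vertices.

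\step{II} We estimate the probability that given vertices are not good. For simultaneous steps, the variables $\xi$ depend on the increments of $\beta$ in disjoint windows. They are independent of each other and of the past, and they have the law $N(0,\sigma^2\tau\mathsf v)$. The signs $\iota$ are determined by the past. By symmetry, the pushes of all steps are independent events of the same probability $p_0$, and
\[-\sigma^2\log p_0\to\frac{2w^2}{\tau\mathsf v}=\frac{2C_1^2\tau}{\mathsf v}\qquad\text{as }\sigma\to0.\]
By \eqref{tau}, $p_0\ge e^{-a_1/(4\sigma^2)}$ for small $\sigma$. In view of \eqref{nstar},
\[\varepsilon_1:=\max\big\{e^{-a_2/\sigma^2},\ 2n_*e^{-a_1/\sigma^2},\ 2(1-p_0)^{n_*}\big\}\to0\qquad\text{as }\sigma\to0.\]
If none of $k$ given vertices is good, then at least $k/3$ of them violate the same one of the three conditions. We take a union bound over the violated conditions, and over the failing steps or the packets without a push. By Lemmas \ref{steps} and \ref{colls} and the independence of the pushes, the probability is at most $\varepsilon_2^k$, where $\varepsilon_2:=3\varepsilon_1^{1/3}$.

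By Step I, all vertices of $\mathcal S$ are then faulty with probability at most $(6\varepsilon_2^{1/6})^{|\mathcal S|}$. This is at most $\varepsilon^{|\mathcal S|}$ for small $\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{MT2}}
Let $\Sigma_0$ be a finite set, and let $\mathrm{Tr}:\Sigma_0^3\to\Sigma_0$. A random field $\eta:\Z\times\Z_+\to\Sigma_0$ has a \emph{fault} at $(j,n)$, $n\ge1$, if
\[\eta(j,n)\ne\mathrm{Tr}\big(\eta(j-1,n-1),\eta(j,n-1),\eta(j+1,n-1)\big).\]
It is an \emph{$\varepsilon$-perturbation} if, for every finite set $\mathcal S$, the probability of a fault at all points of $\mathcal S$ is at most $\varepsilon^{|\mathcal S|}$. This is Toom's notion \cite{Too80}, which assumes neither independence nor a Markov property; see also \cite{Gac23}.

\begin{theorem}[G\'acs \cite{Gac86}]\label{Gacs}
There are $\Sigma_0$, $\mathrm{Tr}$, a map $\mathfrak b:\Sigma_0\to\{0,1\}$, a number $\varepsilon_G>0$, and two configurations $\xi^0,\xi^1\in\Sigma_0^\Z$ such that every $\varepsilon_G$-perturbation with $\eta(\cdot,0)=\xi^i$ satisfies
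\[\PP\{\mathfrak b(\eta(j,n))=i\}\ge\tfrac23\qquad\text{for all }(j,n).\]
\end{theorem}

Later accounts of the construction are \cite{Gac01,Gra01}.

\begin{proof}[Proof of Theorem \ref{MT2}]
\step{I} Run $m$ copies of G\'acs's automaton in parallel, and let $\mathrm{Tr}$ act componentwise on $\Sigma_0^m$. Identify $\Sigma$ with $\Sigma_0^m\times\Sigma_0^m$, and put
\[\mathsf F\big((a,b),(c,c')\big):=\big(\mathrm{Tr}(a,b,c),\mathrm{Tr}(b,c,c')\big).\]
Apply Proposition \ref{simul} with $\varepsilon:=\min\{\varepsilon_G^2,1/15\}$. Define $\eta$ by
\[s_{(j,n)}=\big(\eta(j,n),\eta(j+1,n)\big)\qquad(j+n\text{ even}).\]
A fault in any component of $\eta$ makes the corresponding vertex faulty, and each vertex carries two cells. So each component of $\eta$ is an $\varepsilon_G$-perturbation.

For $\mathbf i\in\{0,1\}^m$, let $u^{\mathbf i}$ be the solution issued from the datum \eqref{data} that corresponds to $\eta(\cdot,0)=(\xi^{i_1},\dots,\xi^{i_m})$. For $1\le r\le m$ and $i\in\{0,1\}$, let $\mathcal A_{r,i}$ be the set of fields whose amplitude at $-d$ encodes a symbol $(a,b)$ with $\mathfrak b(a_r)=i$. These sets are closed, and $\mathcal A_{r,0}\cap\mathcal A_{r,1}=\emptyset$. By Theorem \ref{Gacs},
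\begin{equation}\label{memory}
\PP\{u^{\mathbf i}(kT,\cdot+2j\ell,\cdot)\in\mathcal A_{r,i_r}\}\ge\tfrac23-\tfrac1{15}=\tfrac35
\end{equation}
for all $k\ge0$, $j\in\Z$ and $r$. This proves the second statement.

\step{II} Average the laws of the fields in \eqref{memory} over $1\le k\le N$ and $|j|\le N$. By Lemma \ref{KB}, a subsequence converges to an invariant measure $\mu_{\mathbf i}$ that is invariant under translation by $2\ell$. The Portmanteau theorem gives $\mu_{\mathbf i}(\mathcal A_{r,i_r})\ge3/5$.

Hence the vectors
\[\big(\mu_{\mathbf i}(\mathcal A_{r,1})-\mu_{\mathbf i}(\mathcal A_{r,0})\big)_{r\le m}\in\R^m,\qquad \mathbf i\in\{0,1\}^m,\]
have nonzero entries and realize all sign patterns. No nonzero vector is orthogonal to all of them, so they span $\R^m$. Therefore $m$ of the measures $\mu_{\mathbf i}$ are linearly independent.
\end{proof}

\appendix
\section{The localized energy}\label{appE}
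Call a smooth weight $\rho(x)>0$ \emph{slow} if $|(\log\rho)^{(k)}|\le\varepsilon_0$ for $k=1,2,3$, where $\varepsilon_0$ is a small constant fixed below. Examples are $\rho_R$ and $\rho_R^2$ for $R\ge R_0$, the weight $\varrho(x):=e^{-\gamma\sqrt{1+x^2}}$ for small $\gamma>0$, and their inverses.

Let $H_\rho$ and $V_\rho$ be the weighted versions of $H$ and $V$. Put
\[\|F\|_{r,\rho}:=\Big(\sum_j\|\rho F\|^2_{L^r(D_j)}\Big)^{1/2},\]
and denote the corresponding space by $L^r_\rho$. The Gagliardo--Nirenberg inequality on each $D_j$ gives, for $u\in V_\rho$,
\begin{equation}\label{GN}
\|u\|_{3,\rho}\le C\|u\|_\rho^{2/3}\|\nabla u\|_\rho^{1/3},\qquad\|u\|_{6,\rho}\le C\|u\|_\rho^{1/3}\|\nabla u\|_\rho^{2/3}.
\end{equation}
Estimates close to those of the next lemma appear in \cite{AZ14} and \cite[Appendix C]{Zha26}.

\begin{lemma}\label{stokes}
For slow $\rho$, the projection $\Pi$ is bounded on $L^2_\rho$ and on the weighted space $H^1_\rho$. The Stokes semigroup is analytic and exponentially stable on $H_\rho$ and on $V_\rho$. For $k=0,1,2$,
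\[\|S(t)\Pi F\|_{H^k_\rho}\le Ct^{-k/2}e^{-ct}\min\big\{\|F\|_\rho,\ t^{-1/6}\|F\|_{3/2,\rho}\big\}.\]
\end{lemma}
\begin{proof}
For $v=\nabla^\perp\psi$ put $v^\sharp:=\nabla^\perp(\rho^2\psi)$. This defines isomorphisms $H_\rho\to H_{1/\rho}$ and $V_\rho\to V_{1/\rho}$. By the Poincar\'e inequality in $y$,
\[\|v^\sharp-\rho^2v\|_{1/\rho}\le C\varepsilon_0\|v\|_\rho,\qquad\|\nabla v^\sharp-\rho^2\nabla v\|_{1/\rho}\le C\varepsilon_0\|\nabla v\|_\rho.\]
For small $\varepsilon_0$, the form $\langle u,v^\sharp\rangle$ is therefore coercive on $H_\rho$. For $|\arg(\lambda+c_0)|\le3\pi/4$ we also have
\[\big|\lambda\langle u,\bar u^\sharp\rangle+\nu\langle\nabla u,\nabla\bar u^\sharp\rangle\big|\ge c\big(|\lambda|\|u\|_\rho^2+\|\nabla u\|_\rho^2\big).\]
The Lax--Milgram lemma gives the boundedness of $\Pi$ on $L^2_\rho$ and the sectorial resolvent estimate in $H_\rho$. It also shows that $(\lambda-\nu L)^{-1}L$ is uniformly bounded on $V_\rho$, which gives the resolvent estimate in $V_\rho$.

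Local elliptic estimates for the Dirichlet problems for $\Delta$ and $\Delta^2$, applied to stream functions and summed over $j$, give the $H^1_\rho$-bound for $\Pi$ and the inequality $\|u\|_{H^2_\rho}\le C\|Lu\|_\rho$. This proves the estimate with $\|F\|_\rho$. The other one follows by duality from \eqref{GN} for the weight $1/\rho$, and from the semigroup property.
\end{proof}

For $u\in V_\rho$ and $F\in L^{3/2}_\rho$, define
\begin{equation}\label{Edef}
\EE_\rho(u,F):=2\nu\int_0^\infty\langle\nabla S(t)u,\nabla S(t)\Pi F\rangle_\rho\dd t.
\end{equation}
The integrand is bounded by $Ct^{-2/3}\min\{\|\nabla u\|_\rho,t^{-1/2}\|u\|_\rho\}\|F\|_{3/2,\rho}$. So the integral converges absolutely, and
\begin{equation}\label{Ebound}
|\EE_\rho(u,F)|\le C\|u\|_\rho^{2/3}\|\nabla u\|_\rho^{1/3}\|F\|_{3/2,\rho}.
\end{equation}

\begin{lemma}\label{close}
Let $\tilde\rho\le\rho$ be slow weights with $|(\rho^2)'|+|(\rho^2)''|\le\varepsilon\rho\tilde\rho$. Then
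\[|\EE_\rho(u,F)-\langle u,F\rangle_\rho|\le C\varepsilon\|u\|_\rho\|F\|_{3/2,\tilde\rho}.\]
\end{lemma}
\begin{proof}
By density we may take $u\in\VV$ and $F\in C_c^\infty(D)$. Let $\theta:=\rho^2$, and let $(\rho_1,\rho_2)$ be the pair $(\rho,\tilde\rho)$ in either order. For $w=\nabla^\perp\psi$, the field
\[Z_w:=(I-\Pi)(\theta w)=(I-\Pi)(0,\theta'\psi)\]
is curl-free, and $\|Z_w\|_{H^1_{1/\rho_1}}\le C\varepsilon\|w\|_{\rho_2}$. Moreover,
\begin{equation}\label{Zw}
\langle w,\Pi F\rangle_\rho=\langle w,F\rangle_\rho-\langle Z_w,F\rangle.
\end{equation}
In particular, $|\langle u,\Pi F\rangle_\rho-\langle u,F\rangle_\rho|\le C\varepsilon\|u\|_\rho\|F\|_{3/2,\tilde\rho}$.

Apply \eqref{Zw} to $\Delta v$, where $v$ and $w$ vanish on $\partial D$. This gives
\[\mathfrak r(w,v):=\langle w,Lv\rangle_\rho+\langle\nabla w,\nabla v\rangle_\rho=-\int_D\theta'w\cdot\partial_xv-\langle Z_w,\Delta v\rangle.\]
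Since $\Delta v$ is the rotated gradient of the vorticity and $Z_w$ is curl-free, the last term equals, up to sign, the boundary integral of $(Z_w)_1\curl v$. The trace inequality yields
\[|\mathfrak r(w,v)|\le C\varepsilon\|w\|_{\rho_2}\|v\|_{H^1_{\rho_1}}^{1/2}\|v\|_{H^2_{\rho_1}}^{1/2}.\]
Now take $w=S(t)u$ and $v=S(t)\Pi F$. Then
\[\frac{\mathrm d}{\mathrm dt}\langle w,v\rangle_\rho=-2\nu\langle\nabla w,\nabla v\rangle_\rho+\nu\big(\mathfrak r(w,v)+\mathfrak r(v,w)\big).\]
By Lemma \ref{stokes}, the last term is bounded by $C\varepsilon t^{-11/12}e^{-ct}\|u\|_\rho\|F\|_{3/2,\tilde\rho}$. It remains to integrate over $t>0$.
\end{proof}

Take $\tilde\rho=\rho$ and shrink $\varepsilon_0$. Then $\EE_\rho$ extends to a scalar product on $H_\rho$, and $\EE_\rho(u):=\EE_\rho(u,u)$ lies between $\frac12\|u\|_\rho^2$ and $2\|u\|_\rho^2$. By \eqref{Edef}, $\EE_\rho(u)$ is monotone in $\rho$, and $\EE_\rho(u,Lu)=-\|\nabla u\|_\rho^2$ on the domain of $L$.

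Suppose that $\int\rho^2\dd x<\infty$. Let $v\in L^\infty H_\rho\cap L^2V_\rho$ be a weakly continuous weak solution of
\[\mathrm dv=(\nu Lv+\Pi F)\dd t+\sigma\,\mathrm dW,\qquad F\in L^{6/5}(0,T;L^{3/2}_\rho),\quad\sigma\ge0.\]
Apply It\^o's formula to $\EE_\rho(S(\epsilon)v)$ and let $\epsilon\to0$. The term containing $F$ converges by dominated convergence, thanks to the bound on the integrand in \eqref{Edef}. We obtain
\begin{equation}\label{itogen}
\mathrm d\EE_\rho(v)+2\nu\|\nabla v\|_\rho^2\dd t=2\EE_\rho(v,F)\dd t+\sigma^2q_\rho\dd t+2\sigma\EE_\rho(v,\mathrm dW),
\end{equation}
with $0\le q_\rho\le C\int\rho^2\dd x$. In particular, $v$ is continuous in $H_\rho$.

\begin{proof}[Proof of Lemma \ref{energy}]
Put $\EE_R:=\EE_{\rho_R}$. Lemma \ref{close} applies with $\tilde\rho=\rho_R^2$ and $\varepsilon=C/R$, which gives \eqref{E1}. It also gives \eqref{E2}, since
\begin{gather*}
\|(u\cdot\nabla)u\|_{3/2,\rho_R^2}\le C\|u\|_{6,\rho_R}\|\nabla u\|_R\le C\|\nabla u\|_R^2,\\
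|\langle u,(u\cdot\nabla)u\rangle_R|\le R^{-1}\int_D\rho_R^3|u|^3\le CR^{-1}\|u\|_R\|\nabla u\|_R^2.
\end{gather*}
Because $\sum_j\rho_R(j)^{6/5}<\infty$, the bound \eqref{mom} implies that $(u\cdot\nabla)u\in L^{6/5}(0,T;L^{3/2}_{\rho_R})$ almost surely. So \eqref{itogen} applies, and substituting $\sigma\,\mathrm dW=f\dd t+\sigma\,\mathrm d\widetilde W$ gives \eqref{ito}. The bound on $\langle\mathfrak M\rangle$ holds because $\rho_R\le1$ and the covariance of $W$ is bounded on $L^2$.
\end{proof}

\section{Global well-posedness}\label{appW}
Throughout this appendix, $\EE:=\EE_\varrho$ with $\varrho=e^{-\gamma\sqrt{1+x^2}}$, and
\[\mathcal X_s:=C([s,T];H_\loc)\cap L^2(s,T;H^1_\loc(\overline D)).\]

\begin{lemma}\label{compact}
Consider a family of weakly continuous weak solutions of
\[\partial_t(u-\zeta)=\nu Lu-B(u,u)+\Pi h\qquad\text{on }[0,T],\]
where $u$ and $\zeta$ take values in $H_\loc$ and vanish on $\partial D$. Suppose that $h$ is uniformly bounded, that $\zeta$ ranges in a compact subset of $C([0,T];H^2_\loc(\overline D))$, and that
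\[\NN_j(u)+\sup_t\|\zeta\|^2_{H^2(D_j)}\le C(1+|j|)\]
uniformly. Then the family is precompact in $\mathcal X_s$ for every $s>0$. It is precompact in $\mathcal X_0$ if the initial values are precompact in $H_\loc$.
\end{lemma}
\begin{proof}
Take a sequence in the family, and put $v^k:=u^k-\zeta^k$ and $F^k:=\nu\Delta\zeta^k+h^k-(u^k\cdot\nabla)u^k$. The exponential weight makes all spatial tails uniformly small. By the Aubin--Lions lemma, along a subsequence:
\begin{itemize}
\item $v^k\to v$ strongly in $L^6(0,T;H_\varrho)$ and weakly in $L^2(0,T;V_\varrho)$;
\item $v^k(t)\rightharpoonup v(t)$ in $H_\varrho$, uniformly in $t$;
\item $u^k\to u$ in $L^3_\loc([0,T]\times\overline D)$, and $F^k\rightharpoonup F$ in $L^{6/5}(0,T;L^{3/2}_\varrho)$.
\end{itemize}
The limit solves an equation of the same form. By Lemma \ref{close} and the identity
\[\langle v,(u\cdot\nabla)u\rangle_\varrho=-\frac12\int_D(\varrho^2)'u_1|u|^2-\langle\zeta,(u\cdot\nabla)u\rangle_\varrho,\]
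the integrals $\int_0^t\EE(v^k,F^k)\dd t'$ converge to $\int_0^t\EE(v,F)\dd t'$, uniformly in $t$.

Choose $s'\le s$ such that, along a further subsequence, $v^k(s')\to v(s')$ strongly. Almost every $s'$ will do, and $s'=0$ is allowed under the last hypothesis. By \eqref{itogen} with $\sigma=0$,
\[\EE(v^k(t))+2\nu\int_{s'}^t\|\nabla v^k\|_\varrho^2\dd t'\to\EE(v(t))+2\nu\int_{s'}^t\|\nabla v\|_\varrho^2\dd t',\]
uniformly in $t\in[s',T]$. Both terms are weakly lower semicontinuous, so each of them converges. This remains true along any sequence of times $t_k\to t$. Hence $v^k\to v$ in $\mathcal X_{s'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT1}]
\step{I} We prove a uniform moment bound. Apply Proposition \ref{apriori} with $\QQ=\PP$ and an arbitrary centre. By admissibility, $\E\BB^r\le C_rR^r$, uniformly in $t$ and in the centre. Taking $b=R^{3/2}$ and $y=c_1R^2$, we get $\PP\{\NN>c_1R^2\}\le C_rR^{-r/2}$ for all $R\ge R_0$. Therefore
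\begin{equation}\label{unif}
\sup_{t\ge0}\,\sup_{j\in\Z}\,\E\Big(\sup_{t\le s\le t+1}\|u\|^2_{L^2(D_j)}+\int_t^{t+1}\|\nabla u\|^2_{L^2(D_j)}\dd s\Big)^r\le C_r,
\end{equation}
where $C_r$ depends only on $r$, $\nu$, $W$, $\sigma$, $\|h\|_\infty$ and the uniform local moments of $u_0$.

By Chebyshev's inequality, the hypotheses of Lemma \ref{compact} hold with probability close to $1$, uniformly over translations. Hence the spatial translates of a solution are tight in $\mathcal X_0$. For the same reason, the fields $u(t,\cdot+j,\cdot)$ with $t\ge1$ and $j\in\Z$ are tight in $H_\loc$. In particular, the law of $u(t)$ is admissible.

\step{II} We prove uniqueness. Let $u$ and $u'$ be solutions with the same initial datum and the same noise, and put $g:=u-u'$. Then
\[\partial_tg=\nu Lg-\Pi F,\qquad F:=(u\cdot\nabla)g+(g\cdot\nabla)u'.\]
Define
\[k_j:=\|u\|^3_{L^6(D_j)}+\|\nabla u'\|^2_{L^2(D_j)},\qquad K_n:=\max_{|j|\le n}k_j,\qquad F_n:=F\mathbf 1_{\{|x|\le n\}}.\]
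By \eqref{GN} and \eqref{Ebound},
\[|\EE(g,F_n)|\le CK_n^{1/3}\|g\|_\varrho^{2/3}\|\nabla g\|_\varrho^{4/3}+CK_n^{1/2}\|g\|_\varrho\|\nabla g\|_\varrho\le\nu\|\nabla g\|_\varrho^2+CK_n\EE(g).\]
By \eqref{Ebound} and \eqref{mom}, the variable $Z_n:=2\int_0^T|\EE(g,F-F_n)|\dd t$ satisfies $\E Z_n\le Ce^{-\gamma n}$. For any $\Lambda>0$, formula \eqref{itogen} and the Gronwall inequality give
\begin{equation}\label{gron}
\sup_{t\le T}\EE(g)\le Z_n\exp\Big(C\Lambda T+C\sum_{|j|\le n}\int_0^T(k_j-\Lambda)_+\dd t\Big).
\end{equation}
We have $k_j\le C\|u\|_{L^2(D_j)}\|\nabla u\|^2_{L^2(D_j)}+\|\nabla u'\|^2_{L^2(D_j)}$. When $u$ and $u'$ range over a compact subset of $\mathcal X_0$, the functions $k_0$ are therefore uniformly integrable in time. So the tightness from Step I and \eqref{mom} imply that
\[\epsilon(\Lambda):=\sup_j\E\int_0^T(k_j-\Lambda)_+\dd t\to0\qquad\text{as }\Lambda\to\infty.\]
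With probability at least $1-C\epsilon(\Lambda)$, the exponent in \eqref{gron} is at most $C\Lambda T+\gamma n/2$. Letting first $n\to\infty$ and then $\Lambda\to\infty$, we obtain $g=0$ almost surely.

\step{III} We prove existence. Truncate the stream function of $u_0$, the force $h$, and the processes $\beta_k$ to $\{|x|\le n\}$. The resulting finite-energy problems have unique solutions $u^n$. The proof of \eqref{unif} applies to them, with constants independent of $n$. By Lemma \ref{compact}, the $u^n$ are tight in $\mathcal X_0$, and every limit in law is a solution in the sense of Definition \ref{defsol}.

By Step II and the Gy\"ongy--Krylov criterion \cite{GK96}, the $u^n$ converge in probability to a solution. Each $u^n$ is a fixed non-anticipating function of $(u_0,\beta)$, and the remaining assertions follow.
\end{proof}

\begin{lemma}\label{KB}
Let $h$ be $T$-periodic in $t$ and $2\ell$-periodic in $x$, and let $u$ be a solution with an admissible initial law. Let $\mu_N$ be the average of the laws of $u(kT,\cdot+2j\ell,\cdot)$ over $1\le k\le N$ and $|j|\le N$. Then $(\mu_N)$ is tight, and each of its limit points is an invariant measure that is invariant under translation by $2\ell$.
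\end{lemma}
\begin{proof}
By Step I above, the measures $\mu_N$ and their translates are uniformly tight and have uniformly bounded local moments. So any limit point $\mu$ is admissible, and it is clearly invariant under translation by $2\ell$.

Suppose that $\mu_{N_i}\to\mu$. By \eqref{unif} and Lemma \ref{compact}, the solutions with initial laws $\mu_{N_i}$ are tight in $\mathcal X_0$. Their limits in law are solutions with initial law $\mu$, so uniqueness gives $\mathfrak P_T^*\mu_{N_i}\to\mathfrak P_T^*\mu$.

Again by uniqueness, $\mathfrak P_T^*$ is affine, commutes with translation by $2\ell$, and sends the law of $u(kT)$ to that of $u((k+1)T)$. Hence $\mathfrak P_T^*\mu_N-\mu_N\to0$ in total variation, and $\mathfrak P_T^*\mu=\mu$.
\end{proof}

\end{document}
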